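\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,paralist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\p}{\partial}
\newcommand{\les}{\leqslant}
\newcommand{\g}{\geqslant}
\newcommand{\mc}[1]{\mathcal{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setdefaultenum{(i)}{(a)}{1}{A}

\begin{document}

\title[Cosmic censorship for the Einstein-Dirac system]{On weak cosmic censorship for the Einstein-Dirac system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fermion mass, weak cosmic censorship is shown to fail for the spherically symmetric Einstein-Dirac system: naked singularities form from an open set of smooth, asymptotically flat initial data on $\RR^3$ with positive ADM mass and without trapped spheres.
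\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $m\in\RR$. The Einstein-Dirac system for a Lorentzian metric $g$ on a four-dimensional spin manifold and two classical spinor fields $\Psi_1,\Psi_2$ reads
\begin{equation}\label{eq:ED}
\begin{split}
\mathrm{Ric}_{\mu\nu}-\tfrac12\mathrm{Scal}\,g_{\mu\nu}&=8\pi T_{\mu\nu},\qquad
T_{\mu\nu}=\sum_{j=1}^2\Im\big(\overline{\Psi}_j\gamma_{(\mu}\nabla_{\nu)}\Psi_j\big),\\
-i\gamma^\mu\nabla_\mu\Psi_j+m\Psi_j&=0 .
\end{split}
\end{equation}
The signature is $(-,+,+,+)$, $\gamma^\mu\gamma^\nu+\gamma^\nu\gamma^\mu=-2g^{\mu\nu}$, and $\overline{\Psi}$ is the Dirac adjoint. As in \cite{FSY,VC}, spherical symmetry means that $g$ is rotation invariant and that the two spinors form a singlet, see \eqref{eq:ansatz}. We call an initial data set \emph{admissible} if it is a smooth, complete, asymptotically flat and spherically symmetric solution of the constraint equations on $\RR^3$ whose spinors have compact support.

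Penrose's weak cosmic censorship conjecture \cite{Penrose} predicts that singularities are generically invisible from far away. We use its formulation by Christodoulou \cite{Chr99b}. Consider the outgoing null cone from a large sphere in the initial slice, with an affine generator $L$. At each point of the cone, take the maximal ingoing radial null geodesic whose initial velocity has inner product $-1$ with $L$. Future null infinity is \emph{complete} if the affine lengths of these geodesics tend to infinity as the point moves out along the cone. The conjecture asserts that this holds for generic data.

For the spherically symmetric scalar field, Christodoulou constructed naked singularities \cite{Chr94} and proved that they are non-generic in a class of rough data \cite{Chr99a}; see \cite{AnTan} for the charged case. Further examples were found for the vacuum equations \cite{RSR} and, from smooth data, for a perfect fluid \cite{GHJ}. Recently, solutions from \cite{Chr94} were shown to be stable under perturbations of their own limited regularity \cite{Zheng,SinghZheng}. Open sets of regular data with naked singularities exist for dust \cite{Chr84}, but dust already becomes singular in Minkowski space, which is why such models are usually excluded \cite{Wald}. The Dirac equation is linear and does not have this defect. For \eqref{eq:ED}, Minkowski space is stable \cite{Chen,LMZ}, and so is the Schwarzschild solution in the massless, spherically symmetric case \cite{Tresoldi}. Numerical evolutions show dispersion or black hole formation, separated by a self-similar threshold solution \cite{VC}. In this article we show that a third behaviour occurs on an open set of data.

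The Dirac field violates the null energy condition. At the level of test fields, this has been used to argue that it can destroy a black hole \cite{Toth}. Our solutions resemble Hiscock's model of evaporation \cite{Hiscock}, in which a prescribed flux of null dust first forms a black hole and then removes its mass. Here the flux has to come from a solution of \eqref{eq:ED}, which must be controlled up to the singularity. To prepare it we use a thin shell, in the spirit of the short pulse method \cite{Chr09}, and a version of the Majorana condition. Chadam and Glassey \cite{CG} observed that this condition annihilates the quadratic source in certain Dirac systems on Minkowski space. Candy and Herr \cite{CH} split a general spinor into a large and a small Majorana part, so that only their product enters the source. We use such a splitting for the stress-energy tensor.

Our result is as follows.

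\begin{theorem}\label{thm:main}
Let $m\in\RR$. There is an admissible data set $\mc D$ for \eqref{eq:ED} which has positive ADM mass, no trapped or anti-trapped spheres of symmetry, and the following property. Let $\BB\subset\RR^3$ be a sufficiently large closed ball about the origin. If an admissible data set has spinors supported in the interior of $\BB$ and is sufficiently close to $\mc D$ in $C^\infty(\BB)$, then in its maximal globally hyperbolic development:
\begin{enumerate}
\item\label{it:incomplete} Future null infinity is incomplete. In fact, the affine lengths of the normalised ingoing geodesics from the outgoing cone of $\p\BB$ remain bounded as their initial points tend to infinity.
\item\label{it:naked} There are points $P_n$ along which an eigenvalue of the Einstein tensor tends to infinity. From each $P_n$ a future complete radial null geodesic escapes to infinite area radius. All $P_n$ lie in the causal past of every geodesic in \eqref{it:incomplete} which starts sufficiently far out.
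\end{enumerate}
\end{theorem}

Thus weak cosmic censorship is false for the spherically symmetric Einstein-Dirac system, in contrast to \cite{Chr99a}. By \eqref{it:naked}, a scalar curvature invariant is unbounded in the visible region. In spherical symmetry the constraints reduce to an ordinary differential equation, so the spinors in Theorem \ref{thm:main} can be perturbed freely within the singlet class. We are not aware of an earlier proof that naked singularities form stably from smooth data when gravity is coupled to a free linear field.

Two limitations should be stated. We make no claim about perturbations which break the symmetry. Moreover, negative energy is essential: the Hawking mass of $\mc D$ is negative on an intermediate annulus. The theorem therefore does not contradict those versions of the conjecture which assume the dominant energy condition.

The proof uses neither a self-similar solution nor a spectral analysis, and it does not determine the asymptotics at the first visible singular point. Its main ingredient is the differential inequality \eqref{eq:key}. It bounds the integrated coupling between the two components of the spinor uniformly, however small the area radius becomes.

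\subsection*{Organisation of the paper}
Section \ref{sec:red} contains the equations in double null coordinates and the description of the initial data. Section \ref{sec:sing} treats the region in which the singularity forms, and Section \ref{sec:ext} continues solutions to null infinity. In Section \ref{sec:shell} we construct $\mc D$ and deduce Theorem \ref{thm:main}.

\section{Initial reductions}\label{sec:red}

A rapidly oscillating spinor behaves like null dust, so one might try to compare with Hiscock's metric all the way to the singularity. However, the ingoing and outgoing components of the spinor are coupled by an unbounded coefficient, and at a fixed frequency this coupling cannot be neglected as the area radius tends to zero. We therefore keep it, and arrange that its contribution to the Einstein equations has a favourable sign.

Write
\[
g=-4\Omega^2\,du\,dv+r^2g_{\sph^2}.
\]
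For $\omega\in\sph^2$ we use the orthonormal frame consisting of $(2\Omega)^{-1}(\p_v+\p_u)$ and the three vectors $\omega_i(2\Omega)^{-1}(\p_v-\p_u)+r^{-1}\nabla_{\sph^2}\omega_i$. With the standard Dirac matrices, the Pauli matrices $\sigma^i$, and the standard basis $e_1,e_2$ of $\CC^2$, the singlet is
\begin{equation}\label{eq:ansatz}
\Psi_j=\frac{1}{r\sqrt{32\pi\Omega}}\begin{pmatrix}(q+p)\,\omega_i\sigma^ie_j\\ (q-p)\,e_j\end{pmatrix},
\end{equation}
where $p,q$ are complex functions of $(u,v)$. The singlet of opposite parity is obtained by multiplying with $\gamma^5$, which reverses the sign of $m$. Put
\[
R=r^2,\qquad b=\log(\Omega^2r),\qquad z=p\bar q .
\]
Then
\begin{gather*}
4\pi r^2T_{vv}=\Im(p\bar p_v),\qquad 4\pi r^2T_{uu}=\Im(q\bar q_u),\\
4\pi r^2T_{uv}=\Omega(r^{-1}\Im z+m\Re z).
\end{gather*}
The remaining components follow from the symmetry and from $\operatorname{tr}T=-m\sum_j\overline\Psi_j\Psi_j$. In particular, the tangent planes of the spheres are eigenspaces of the Einstein tensor, with eigenvalue
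\begin{equation}\label{eq:lambda}
\lambda=\Omega^{-1}r^{-3}\Im z .
\end{equation}
The system \eqref{eq:ED} becomes
\begin{equation}\label{eq:sys}
\begin{split}
p_u&=\Omega(r^{-1}-im)q,\qquad q_v=-\Omega(r^{-1}+im)p,\\
R_{uv}&=-2\Omega^2+2\Omega(r^{-1}\Im z+m\Re z),\\
R\,b_{uv}&=\Omega^2-\Omega(3r^{-1}\Im z+m\Re z),
\end{split}
\end{equation}
together with the constraints
\begin{equation}\label{eq:constr}
R_{vv}-R_vb_v=-2\Im(p\bar p_v),\qquad R_{uu}-R_ub_u=-2\Im(q\bar q_u).
\end{equation}
With $\nu=\Omega(r^{-1}+im)=e^{b/2}(R^{-3/4}+imR^{-1/4})$, the Dirac equations give $\p_u\Im(p\bar p_v)=\Im(\nu_vz-\nu z_v)$. It follows from \eqref{eq:sys} that the difference of the two sides of the first constraint is independent of $u$. In the same way the second one is propagated in $v$. We also have conservation of charge,
\begin{equation}\label{eq:charge}
\p_u|p|^2+\p_v|q|^2=0 .
\end{equation}
Under a reparametrisation of $u$ and $v$, the quantities $\Omega^2du\,dv$, $|p|^2dv$ and $|q|^2du$ are invariant.

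The right-hand sides in \eqref{eq:sys} contain no derivatives. Hence, in $\{r>0\}$, both the Cauchy problem and the characteristic problem are systems of Volterra equations. Smooth data give a unique smooth local solution, which depends continuously on the data and on $m$. It can be continued as long as $|\log R|+|b|+|p|+|q|$ stays bounded.

In addition we use two standard facts about \eqref{eq:ED}, see \cite{FR,MN}. Smooth data have a unique maximal globally hyperbolic development, which contains all other developments and inherits the symmetry. Furthermore, Cauchy stability holds: on a compact part of a development, the solution persists and changes little in $C^\infty$ under small changes of $m$ and of the data. The latter is needed only near the centre, in a region where our reference metric is flat.

For $m=0$, the role of the Majorana condition is played by the reality of $(p,q)$, up to a constant phase.

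\begin{lemma}\label{lem:majorana}
Let $m=0$ and write $(p,q)=(\varphi_1,\varphi_2)+i(\chi_1,\chi_2)$ with real $\varphi,\chi$. Then $\varphi$ and $\chi$ solve the Dirac equations separately, and $T$ is bilinear in $(\varphi,\chi)$. In particular, let $\epsilon>0$, $c\in\RR$, and let $f\in C_c^\infty(\RR)$ be real-valued. Then Minkowski space, with $r=\epsilon v-u$ and $\Omega^2=\epsilon$, together with
\begin{equation}\label{eq:flat}
p=ic\,\epsilon^{1/2}\big(f'(\epsilon v)-D\big),\quad q=ic\big(f'(u)-D\big),\quad D=\frac{f(\epsilon v)-f(u)}{\epsilon v-u},
\end{equation}
is a smooth solution of \eqref{eq:ED}.
\end{lemma}
\begin{proof}
The Dirac equations have real coefficients, and
\[
\Im z=\chi_1\varphi_2-\varphi_1\chi_2,\qquad \Im(p\bar p_v)=\chi_1\p_v\varphi_1-\varphi_1\p_v\chi_1,
\]
with a similar formula for $q$. So $T=0$ for \eqref{eq:flat}. The Dirac equations follow from $rD_u=D-f'(u)$ and $rD_v=\epsilon(f'(\epsilon v)-D)$. To check regularity at the centre we may assume that $\epsilon=1$. Then $(q-p)/r$ and $(q+p)/r^2$ are smooth functions of $u+v$ and $r^2$, so \eqref{eq:ansatz} is smooth.
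\end{proof}

Next we describe initial data. The Hawking mass $M$ is defined by
\[
N:=1-2M/r=-r_ur_v/\Omega^2 .
\]
We consider curves $\Sigma$ along which $r_u<0<r_v$ and $dr=2r_u\,du=2r_v\,dv$. The induced metric is then $N^{-1}dr^2+r^2g_{\sph^2}$. The values of $r_u$ and $r_v$ on $\Sigma$ only fix the coordinates, and $p,q$ are free. Once $M$ is known, \eqref{eq:constr} determines $b_u$ and $b_v$. These values must be compatible with the derivative of $b$ along $\Sigma$. Since
\[
2\Omega^2M_v=4\pi r^2(r_vT_{uv}-r_uT_{vv}),\qquad 2\Omega^2M_u=4\pi r^2(r_uT_{uv}-r_vT_{uu}),
\]
the compatibility condition is
\begin{equation}\label{eq:mass}
M'=\frac N2\Big(\frac{\Im(p\bar p')}{r_v}+\frac{\Im(q\bar q')}{r_u}\Big)+\frac1\Omega\Big(\frac{\Im z}{r}+m\Re z\Big),
\end{equation}
where the prime denotes $d/dr$ along $\Sigma$. If $p,q$ have compact support in $\{r>0\}$, and the solution of \eqref{eq:mass} with $M(0)=0$ satisfies $N>0$, we obtain an admissible data set. It has no trapped or anti-trapped spheres, and outside the support of the spinors it is a static slice of a Schwarzschild metric.

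Finally, we introduce a small parameter $\epsilon>0$ by setting
\[
(x,y)=\epsilon^{1/4}(p,q),\qquad B=b-\log\epsilon,\qquad k=\epsilon^{-1/2}\Omega/r=e^{B/2}R^{-3/4}.
\]
In these variables \eqref{eq:sys} reads
\begin{equation}\label{eq:sys2}
\begin{aligned}
x_u&=\epsilon^{1/2}k(1-imr)y,&\qquad y_v&=-\epsilon^{1/2}k(1+imr)x,\\
R_{uv}&=2kW_1,& B_{uv}&=-3kR^{-1}W_2,
\end{aligned}
\end{equation}
where
\[
W_1=\Im(x\bar y)+E,\qquad W_2=\Im(x\bar y)+\tfrac13E,\qquad E=mr\Re(x\bar y)-\epsilon kR .
\]

\section{The singular region}\label{sec:sing}

Let $v_1=6+3\epsilon$. We solve \eqref{eq:sys2} with smooth characteristic data. That is, $R,B,x$ are prescribed on $\{-3\}\times[2,v_1]$, and $R,B,y$ are prescribed on $[-3,-1]\times\{2\}$. Given $C_0\g1$ and $\eta\in(0,1)$, we impose the following conditions.
\begin{enumerate}[(H1)]
\item On both segments $\frac14\les R\les C_0$ and $|B|\les2$, and the tangential derivatives of $R$ and $B$ are bounded by $C_0$.
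\item On $v=2$ we have $|y+i\eta|\les\eta/20$. On $u=-3$ we have $|x|\les2$, and $|x-1|\les1/20$ for $v\les6$.
\item On $v=2$ we have $R_u\les-1$, and $R(-1,2)\les\frac34$. On $u=-3$ we have $R_v\les-\frac34$ for $v\in[2,4]$, and $R_v\g1$ for $v\in[5,6]$.
\end{enumerate}
By (H3), the outgoing rays first contract and then expand again.

\begin{theorem}\label{thm:sing}
Let $0<\eta\les(256e^3C_0^{1/4})^{-1}$. There are $C_1,\epsilon_0>0$, depending only on $C_0$ and $\eta$, with the following property. If $\epsilon,|m|\les\epsilon_0$ and {\rm(H1)--(H3)} hold, then there is $u_*\in(-3,-1]$ such that the solution exists on $[-3,u_*)\times[2,v_1]$. On $[-3,u_*)\times[2,6]$ we have
\begin{equation}\label{eq:blowup}
\inf r=0,\qquad \lambda\g C_1^{-1}r^{-5/2},
\end{equation}
and on $[-3,u_*)\times\{v_1\}$ we have
\begin{equation}\label{eq:exit}
\tfrac12\les R\les C_1,\qquad B\les7,\qquad |y|\les2 .
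\end{equation}
\end{theorem}

The proof rests on an a priori estimate which requires no lower bound for $R$. In this section $C$ denotes constants that depend only on $C_0$ and $\eta$.

\begin{lemma}\label{lem:apriori}
Assume {\rm(H1)} and {\rm(H2)}, and let $\epsilon,|m|\les\epsilon_0$ with $\epsilon_0$ small. Suppose that the solution exists on a rectangle $[-3,\bar u]\times[2,\bar v]$ with $\bar u\les-1$ and $\bar v\les6$. Then on this rectangle
\begin{equation}\label{eq:W}
\tfrac12\eta\les W_1,W_2\les2\eta,
\end{equation}
as well as $B\les6$, $R\les C$, $|x-1|\les\frac1{10}$ and $|y+i\eta|\les\frac\eta{10}$.
\end{lemma}
\begin{proof}
At the corner $(-3,2)$, \eqref{eq:W} holds with strict inequalities. By continuity it is enough to assume \eqref{eq:W} on a rectangle, and to deduce the other bounds and a strict improvement of \eqref{eq:W}.

Under this assumption $R_{uv}\g\eta k$ and $B_{uv}\les-\frac32\eta k/R$. Hence
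\[
B(u,v)\les B(u,2)+B(-3,v)-B(-3,2)\les6 .
\]
Let $K(u,v)=\int_{-3}^uk(u',v)\,du'$. Integration in $u$ gives
\[
R_v\g-C_0+\eta K,\qquad B_v\les C_0-\frac{3\eta}2\int_{-3}^u\frac kR\,du' .
\]
We insert these bounds into $k_v=k\big(\frac12B_v-\frac34R_v/R\big)$ and integrate in $u$. Suppressing the variable $v$, we find
\begin{align*}
K_v(u)\les{}&\frac{C_0}2K(u)-\frac{3\eta}4\int_{-3}^uk(u')\int_{-3}^{u'}\frac kR(u'')\,du''\,du'\\
&+\frac34\int_{-3}^u\frac kR(u')\big(C_0-\eta K(u')\big)\,du' .
\end{align*}
By Fubini's theorem, the double integral equals $\int_{-3}^u\frac kR(u')\big(K(u)-K(u')\big)\,du'$. The terms containing $K(u')$ cancel, and we are left with
\begin{equation}\label{eq:key}
K_v\les\frac{C_0}2K+\frac34\big(C_0-\eta K\big)\int_{-3}^u\frac kR\,du' .
\end{equation}
The last integral may be arbitrarily large, but its coefficient is non-positive whenever $K\g C_0/\eta$. Since $K(u,2)\les16$ by (H1), we conclude that
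\[
K\les e^{2C_0}\max\{16,C_0/\eta\}.
\]
The equations for $R$ and $B$ are symmetric in $u$ and $v$, so the same argument bounds $\int_2^vk\,dv'$. Thus
\begin{equation}\label{eq:kint}
\int_{-3}^uk\,du'+\int_2^vk\,dv'\les C .
\end{equation}

Now $R_v\les C_0+4\eta K\les C$, and therefore $R\les C$. The Dirac equations and \eqref{eq:kint} give
\[
|x-x(-3,v)|\les C\epsilon^{1/2}\sup|y|,\qquad |y-y(u,2)|\les C\epsilon^{1/2}\sup|x| .
\]
For small $\epsilon$, (H2) yields $|x-1|\les\frac1{10}$ and $|y+i\eta|\les\frac\eta{10}$, and hence $|x\bar y-i\eta|\les\frac\eta4$. Finally, $kR=e^{B/2}R^{1/4}\les C$, so $|E|\les C(|m|+\epsilon)\les\frac\eta8$. It follows that $\frac58\eta\les W_1,W_2\les\frac{11}8\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
We first show that the solution cannot exist on all of $[-3,-1]\times[2,4]$. Suppose that it does. By Lemma \ref{lem:apriori},
\[
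0<R_{uv}\les4e^3\eta R^{-3/4}.
\]
Consider a rectangle with corner $(-3,2)$ on which $R_u,R_v\les-\frac12$. There $R\les C_0$, and the integral of $R^{-3/4}$ along any coordinate segment is at most $8C_0^{1/4}$. From (H3) we get
\[
R_u,R_v\les-\tfrac34+32e^3C_0^{1/4}\eta\les-\tfrac58 .
\]
By continuity, $R_u,R_v\les-\frac12$ on the whole of $[-3,-1]\times[2,4]$. But then $R(-1,4)\les\frac34-1<0$, a contradiction.

Let $u_*$ be the supremum of all $\bar u\les-1$ such that the solution exists on $[-3,\bar u]\times[2,6]$. Local existence along $u=-3$ gives $u_*>-3$. Suppose that $\inf R>0$ on $[-3,u_*)\times[2,6]$. By Lemma \ref{lem:apriori}, $k$ and $B_{uv}$ are then bounded, so $B$ is also bounded below. Thus the solution extends to $u=u_*$, and beyond it if $u_*<-1$. This contradicts either the previous paragraph or the definition of $u_*$. Hence $\inf R=0$. Moreover, \eqref{eq:lambda} gives
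\[
\lambda=\epsilon^{-1}e^{-B/2}r^{-5/2}\Im(x\bar y)\g\tfrac34e^{-3}\eta\,r^{-5/2},
\]
which proves \eqref{eq:blowup}.

It remains to prove \eqref{eq:exit}. Since $R_{uv}>0$, we have $R_v(u,v)\g R_v(-3,v)\g1$ for $v\in[5,6]$. Together with Lemma \ref{lem:apriori}, this shows that on $[-3,u_*)\times\{6\}$
\[
1\les R\les C,\qquad B\les6,\qquad |y|\les1 .
\]
On $[-3,u_*)\times[6,v_1]$ we make the bootstrap assumptions $\frac12\les R\les2C$, $B\les7$, $|x|\les3$ and $|y|\les2$. Then $k$ is bounded. By \eqref{eq:sys2} and (H1), so are $R_v$, $B_v$, $y_v$ and $\epsilon^{-1/2}x_u$, uniformly in $u$ and $\epsilon$. As $v_1-6=3\epsilon$, the assumptions are improved for small $\epsilon$, and $B$ stays bounded below on compact subsets. So the solution exists up to $v=v_1$ and satisfies \eqref{eq:exit}.
\end{proof}

\section{The exterior region}\label{sec:ext}

Theorem \ref{thm:sing} gives no control of $q_u$ or $b_u$ as $u\to u_*$. We thus need a continuation result which does not involve these derivatives.

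Let $U$ be a bounded interval which contains its left endpoint $u_a$. Consider smooth characteristic data for \eqref{eq:sys} on $\{u_a\}\times[v_a,\infty)$ and $U\times\{v_a\}$. Put
\[
V(v)=R_v(u_a,v),\qquad r_0(u)=r(u,v_a),\qquad r_-=\inf_Ur_0,
\]
and assume that $V>0$ and $r_->0$. We define
\begin{gather*}
\alpha(u)=\frac{e^{b(u,v_a)}}{V(v_a)},\qquad \rho(v)^2=r_-^2+\frac12\int_{v_a}^vV\,dv',\qquad I=\int_U\alpha\,(r_0^{-1}+|m|)^2\,du,\\
Q=\int_U|q(u,v_a)|^2\,du+\int_{v_a}^\infty|p(u_a,v)|^2\,dv .
\end{gather*}

\begin{theorem}\label{thm:ext}
Let $0<\delta\les\frac1{100}$. Suppose that on $u=u_a$
\begin{equation}\label{eq:E1}
\Big|\log\frac{e^b}{\alpha(u_a)V}\Big|\les\delta,\qquad r|p|^2\les\delta\,r_-V,
\end{equation}
and that
\begin{equation}\label{eq:E2}
\int_U\frac\alpha{r_0}\,du+\frac{QI}{r_-}\les\delta .
\end{equation}
Then the solution exists on $U\times[v_a,\infty)$ and satisfies
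\begin{equation}\label{eq:Econcl}
\begin{gathered}
\Big|\frac{R_v}V-1\Big|\les12\delta,\qquad \Big|\log\frac{e^b}{\alpha V}\Big|\les57\delta,\\
|p|\les|p(u_a,v)|+\Big(\frac{2QIV}\rho\Big)^{1/2}.
\end{gathered}
\end{equation}
\end{theorem}

The hypotheses are invariant under reparametrisations of $u$ and $v$. By \eqref{eq:constr}, the left-hand sides in \eqref{eq:E1} vanish if $p=0$ on $u=u_a$.

\begin{proof}
Assume that $R_v\g V/2$ and $e^b\les2\alpha V$ on a compact rectangle with corner $(u_a,v_a)$. Then
\[
r^2\g r_0^2+\frac12\int_{v_a}^vV\,dv'\g\max\{r_0^2,\rho^2\}.
\]
As $\Omega^2=e^b/r$, condition \eqref{eq:E2} gives $\int\Omega^2\,du\les2\delta V$ and
\[
\iint\frac{\Omega^2}R\,du\,dv\les2\int\alpha\int V\Big(r_0^2+\frac12\int_{v_a}^vV\Big)^{-3/2}dv\,du\les8\int\frac\alpha{r_0}\,du\les8\delta .
\]
Let $n=\Omega(r^{-1}+|m|)$. Then $\int n^2\,du\les2IV/\rho$, and \eqref{eq:charge} gives $\int|q|^2\,du\les Q$. The bound for $p$ in \eqref{eq:Econcl} now follows from $|p_u|\les n|q|$ and the Cauchy-Schwarz inequality. Combined with \eqref{eq:E1} and \eqref{eq:E2}, it yields $|p|\les(1+\sqrt2)(\delta r_-V/\rho)^{1/2}$. Therefore
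\[
\int n|p||q|\,du\les4\delta\,\frac{r_-V}\rho .
\]
Since $r_-\les\rho$, the equation for $R$ gives $|R_v-V|\les4\delta V+8\delta V$. Since $\int V\rho^{-3}dv\les4/r_-$, the equation for $b$ gives
\[
\iint|b_{uv}|\,du\,dv\les8\delta+12\delta r_-\int\frac V{\rho^3}\,dv\les56\delta .
\]
Together with \eqref{eq:E1} and the definition of $\alpha$, this proves \eqref{eq:Econcl}. As $12\delta<\frac12$ and $57\delta<\log2$, both assumptions are improved. On each compact rectangle we have now bounded $\log R$, $b$ and $p$, and a bound for $q$ follows by integrating in $v$. Hence the solution can be continued.
\end{proof}

\section{The collapsing shell}\label{sec:shell}

We now construct data which lead to the situation of Section \ref{sec:sing}. Fix a smooth function $G$ with $-1\les G'\les800$ and
\begin{gather*}
G=0\text{ on }(-\infty,1],\qquad G'\les0\text{ on }[1,2],\qquad G(2)=-\tfrac12,\\
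G'=-1\text{ on }[2,4],\qquad G'=800\text{ on }[5,\infty).
\end{gather*}
Note that $G\g-\frac72$. Fix also a real $f\in C_c^\infty((-4,-\frac12))$ with $f(u)=u\log|u|$ on $[-3,-1]$. Then $h(u):=u\,(f(u)/u)'$ equals $1$ on $[-3,-1]$. Let $\eta>0$ be small and $0<\epsilon\les\eta^4$. Choose a smooth function $0\les\zeta\les1$ which is supported in $(0,6+\epsilon)$ and equals $1$ on $[1,6]$.

Let $\Sigma$ be the curve, as in Section \ref{sec:red}, which passes through $(u,v)=(-1/\epsilon,0)$ with $r=1/\epsilon$, and on which
\[
r_u=-1,\qquad r_v=\epsilon+\frac{G'(v)}{2r}.
\]
For $v\les1$ this gives $r=\epsilon v-u$ and $u+\epsilon v=-1/\epsilon$. For $v\g0$ we have $\epsilon/2\les r_v\les401\epsilon$. So on $0\les v\les v_1$, both $r$ and $|u|$ equal $1/\epsilon+O(\epsilon)$. We denote by $u_1$ the value of $u$ on $\Sigma$ at $v=v_1$. The spinor consists of three shells with disjoint supports.
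\begin{enumerate}[(a)]
\item For $v\les0$ it is the restriction of \eqref{eq:flat}, with $c=-\eta\epsilon^{-1/4}$. On $\Sigma$ it vanishes unless $-4<\epsilon v<-\frac12$.
\item For $0\les v\les6+\epsilon$ we take $q=0$ and $p=\epsilon^{-1/4}\zeta(v)\big(1+\frac i2\epsilon^{1/2}G'(v)\big)$.
\item For $v\g6+\epsilon$ we take $p=0$ and $q=A(r)e^{i\xi r}$. Here $A\not\equiv0$ is smooth and real, $|A|\les1$, and $A$ is supported where $6+\epsilon<v<6+2\epsilon$.
\end{enumerate}
Shell (a) carries no energy. It bounces off the centre and meets the large real part of shell (b), which produces the sign of $\Im(x\bar y)$ required in (H2). The small imaginary part of (b) produces the mass. Shell (c) is outgoing, and only serves to make the ADM mass positive.

We solve \eqref{eq:mass} for $m=0$. In (b) we have $\Im(p\,d\bar p/dv)=-\frac12\zeta^2G''=-\frac12G''$. Hence
\[
M=-\frac{G'(v)}{4\epsilon},\qquad N=\frac{r_v}\epsilon,\qquad \Omega^2=\epsilon\qquad\text{for }v\les6+\epsilon .
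\]
In (c) the equation is $M'=\frac12\xi A^2N$. For $\xi\g0$ it preserves $N>0$, and $M$ is non-decreasing. While $M\les1/(4\epsilon)$ we have $N\g\frac12$, so the final mass exceeds $1/(4\epsilon)$ for large $\xi$. By continuity we can choose $\xi$ so that the final mass is exactly $1/(4\epsilon)$. Then $\frac12\les N\les401$ on $\Sigma$, and $\Omega^2$ is comparable to $\epsilon$.

On the part $0\les v\les v_1$ of $\Sigma$ we have $z=0$ and $du/dv=-r_v$. Differentiating $R_v=2\epsilon r+G'$ along $\Sigma$ gives $R_{vv}=4\epsilon r_v+G''-2\Omega^2r_v$. Thus \eqref{eq:constr} yields
\begin{equation}\label{eq:onSigma}
R_v=2+G'+O(\epsilon^2),\qquad B_v=\frac{2\epsilon-\Omega^2}r=O(\epsilon^2).
\end{equation}

For small $|m|$ we keep $r_u,r_v,p,q$ and solve \eqref{eq:mass} again. This defines admissible data $\mc D_m$ which depend smoothly on $m$. They have positive ADM mass and satisfy $r_u<0<r_v$. The map $(g,\Psi_j,m)\mapsto(s^2g,s^{-1/2}\Psi_j,m/s)$, $s>0$, preserves \eqref{eq:ED}. Consequently, Theorem \ref{thm:main} is a corollary of the next statement.

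\begin{theorem}\label{thm:reduced}
The parameters $\eta$ and $\epsilon$ can be chosen so that, for some $m_0>0$ and all $|m|\les m_0$, the data $\mc D=\mc D_m$ have the properties stated in Theorem \ref{thm:main}.
\end{theorem}

We begin by following the shells inwards. Let $\mc K$ be the compact set of points in the causal future of $\Sigma$ for which either $u\les-3$ and $v\les v_1$, or $u\les-1$ and $v\les2$. In the next lemma all implicit constants are absolute.

\begin{lemma}\label{lem:shell}
If $\eta$ is small and $\epsilon\les\eta^4$, then the solution with $m=0$ and data $\mc D_0$ exists on $\mc K$. At points of $\mc K$ with $v\g0$ and $u\g-1/\epsilon$ we have $R\g u^2/4$ and
\begin{align*}
R&=u^2+G+O(\eta+\epsilon|u|),& B&=\log|u|+O(\eta),\\
R_v&=G'+O(\eta+\epsilon|u|),& B_v&=O(\eta),\\
R_u&=2u+O(\eta),& B_u&=1/u+O(\eta),\\
x&=\zeta+O(\epsilon^{1/2}),& y&=-i\eta h(u)+O(\epsilon^{1/2}/|u|).
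\end{align*}
At points with $u\les-1/\epsilon$, the quantities $\epsilon r$ and $\Omega^2/\epsilon$ are comparable to $1$, and $|y|\les1$.
\end{lemma}
\begin{proof}
For $v\les0$ the solution is given by Lemma \ref{lem:majorana}. In particular,
\[
R=u^2,\qquad B=\log|u|,\qquad y=-i\eta h(u)\qquad\text{on }v=0 .
\]

Next consider the triangle $u_1\les u\les-1/\epsilon$, whose width in $u$ is $O(\epsilon)$. Assume there that $|R-\epsilon^{-2}|\les\epsilon^{-1}$, that $|x|,|y|\les3$, and that $B$ differs by at most $1$ from its value at the point of $\Sigma$ with the same $u$. Then $k=O(\epsilon)$, and \eqref{eq:sys2} gives
\[
R_{uv}=O(\epsilon),\qquad B_{uv}=O(\epsilon^3),\qquad x_u,y_v=O(\epsilon^{3/2}).
\]
Integrating in $u$ from $\Sigma$, we see that the estimates $R_v=2+G'+O(\epsilon^2)$ and $B_v=O(\epsilon^2)$ from \eqref{eq:onSigma} persist, and that $x=\zeta+O(\epsilon^{1/2})$. Integrating in $v$, we find that $R$, $B$ and $y$ change by $O(1)$, $O(\epsilon^2)$ and $O(\epsilon^{3/2})$, respectively. This improves the assumptions and proves the last assertion. It also provides the data on $u=-1/\epsilon$.

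In the remaining region we assume that
\[
|R-u^2-G|\les\tfrac14|u|,\qquad \big|B-\log|u|\big|\les1,\qquad |x|\les3 .
\]
By the lower bounds for $G$, this implies $R\g u^2/4$. It also implies $r=|u|+O(1)$ and $k=O(1/|u|)$. Integrating the equation for $y$ in $v$ gives the asserted estimate for $y$, and hence $|y|=O(\eta/|u|)$. Integrating the equation for $x$ in $u$ then gives the estimate for $x$. Next,
\[
B_{uv}=O(\epsilon u^{-2}+\eta u^{-4}),
\]
so that $B_v=O(\eta/|u|)$, $B=\log|u|+O(\eta/|u|)$ and $B_u=1/u+O(\eta)$. In particular $e^B/r=1+O(1/|u|)$, and thus
\[
R_{uv}=-2\epsilon\frac{e^B}r+2k\Im(x\bar y)=-2\epsilon+O\Big(\frac\epsilon{|u|}+\frac\eta{u^2}\Big).
\]
Integration in $v$ gives $R_u=2u+O(\eta)$. Since $\epsilon\log(1/\epsilon)\les\eta$, integration in $u$ gives
\[
R_v=2+G'-2\epsilon(u+1/\epsilon)+O(\eta)=G'+2\epsilon|u|+O(\eta).
\]
A further integration in $v$ yields the estimate for $R$. For small $\eta$, all three assumptions are improved.
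\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduced}]
We proceed in four steps.

\emph{Step 1: Choice of the parameters.} By Lemma \ref{lem:shell} there is an absolute constant $C_0$ such that, for all small $\eta$ and $\epsilon\les\eta^4$, the development of $\mc D_0$ satisfies (H1)--(H3) with strict inequalities. We fix such an $\eta$, small enough for Theorem \ref{thm:sing}. From now on $C$ may depend on $\eta$, but not on $\epsilon$.

On the segment $[-1/\epsilon,-3]\times\{v_1\}$, Lemma \ref{lem:shell} gives $\Omega^2=\epsilon e^B/r\les3\epsilon$, $r\g|u|/2$ and $|y|\les C/|u|$. The interval $[u_1,-1/\epsilon]$ has length $O(\epsilon)$. Therefore, on $[u_1,-3]\times\{v_1\}$ we have $r>1$ and
\begin{equation}\label{eq:cone}
\int\Omega^2\,du<\tfrac72,\qquad \int\frac{\Omega^2}r\,du<C\epsilon\log\tfrac1\epsilon,\qquad \int|q|^2\,du<C\epsilon^{-1/2}.
\end{equation}
Moreover, $R_v(u_1,v_1)=2\epsilon r+800>800$.

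All these conditions are open. For nearby data, we keep the coordinates $u,v$ on the initial slice and require $u=\epsilon v$ on the centre. By Cauchy stability, the solution exists on $\mc K$ and satisfies the same inequalities, provided that $m$ is small and the data are close to $\mc D_0$ on a neighbourhood of $\Sigma\cap\{v\les v_1\}$. If $\epsilon$ and $|m|$ are small, Theorem \ref{thm:sing} applies and yields $u_*\in(-3,-1]$.

Consider the segment $U\times\{v_1\}$ with $U=[u_1,u_*)$, and use the notation of Section \ref{sec:ext} with $(u_a,v_a)=(u_1,v_1)$. By \eqref{eq:exit} we have $\Omega^2\les C\epsilon$ and $|q|^2\les4\epsilon^{-1/2}$ on $[-3,u_*)\times\{v_1\}$. Together with \eqref{eq:cone}, this gives $r_-\g\frac12$ and
\[
\int_U\frac\alpha{r_0}\,du<\frac4{800},\qquad I\les C\epsilon\log\tfrac1\epsilon+C(\epsilon)m^2,\qquad \int_U|q|^2\,du\les C\epsilon^{-1/2}.
\]
We fix $\epsilon$ small, and then $m_0$ small. In this way, for $|m|\les m_0$ and all data close to $\mc D_m$, everything above applies, and \eqref{eq:E2} holds with $\delta=\frac1{100}$ as soon as $\int_{v_1}^\infty|p(u_1,v)|^2dv\les1$.

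\emph{Step 2: The region $u\les u_1$.} Fix $|m|\les m_0$. Let $\BB$ be a closed ball whose interior contains $\Sigma\cap\{v\les v_1\}$, and let $u_\BB<u_1$ be the value of $u$ on $\p\BB$. Consider admissible data with spinors supported in the interior of $\BB$. By Birkhoff's theorem, the region $u\les u_\BB$ is part of a Schwarzschild exterior. On the cone $u=u_\BB$ we have $p=0$, $R_v>0$ and $r\to\infty$.

We claim that, for data close to $\mc D_m$, the solution exists on all of $\{u\les u_1\}$ in the future of $\Sigma$. We further claim that on $\{u_1\}\times[v_1,\infty)$ we have $R_v>0$ and $r\to\infty$, and that
\begin{equation}\label{eq:three}
\operatorname{osc}\,\log\frac{e^b}{R_v},\qquad \sup\frac{r|p|^2}{R_v},\qquad \int|p|^2\,dv
\end{equation}
all tend to zero as the data tend to $\mc D_m$ in $C^\infty(\BB)$.

For $\mc D_m$ itself, the region $u\les u_1$ is part of a Schwarzschild exterior, and the three quantities vanish. In Eddington-Finkelstein double null coordinates we have $\Omega^2=N\les1$, and $R_v=2(r-2M)$. Hence the invariant expression
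\[
R_v(u_\BB,v)^{-1}\int_{u_\BB}^{u_1}\Omega^2(u,v)\,du
\]
tends to zero as $v\to\infty$. Given $\delta'\in(0,\frac1{100}]$, choose $v_2$ so large that it is less than $\delta'/2$ at $v=v_2$. For data close to $\mc D_m$, continuous dependence gives the solution up to $v=v_2$, and the spinor there is as small as we wish.

Thus Theorem \ref{thm:ext} applies on $[u_\BB,u_1]\times[v_2,\infty)$, with $\delta=\delta'$ and with arbitrarily small $Q$. By \eqref{eq:Econcl}, the part $v\g v_2$ contributes $O(\delta')$ to the first quantity in \eqref{eq:three}. By \eqref{eq:Econcl} and \eqref{eq:charge}, it contributes at most $C(v_2)Q$ to the other two. Here we used that $r/\rho$ is bounded. Since $\delta'$ was arbitrary, the claim follows.

\emph{Step 3: The region $u_1\les u<u_*$.} By Step 2, for data sufficiently close to $\mc D_m$, the cone $u=u_1$ satisfies \eqref{eq:E1} with $\delta=\frac1{100}$, and carries charge at most $1$. By Step 1, \eqref{eq:E2} holds as well. So Theorem \ref{thm:ext} gives the solution on $[u_1,u_*)\times[v_1,\infty)$.

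We have now constructed a solution of \eqref{eq:sys} on the whole future of $\Sigma$ with $u<u_*$. The constraints are propagated, so it solves \eqref{eq:ED}. This region is a past set in the future of $\Sigma$, and hence is part of the maximal development.

On each outgoing ray $u=\mathrm{const}\in[u_1,u_*)$, \eqref{eq:Econcl} shows that $r\to\infty$ and that $\Omega^2$ is comparable to $r_v$. As $\int\Omega^2dv$ is an affine parameter, the ray is future complete. By \eqref{eq:blowup} there are points $P_n$ with $(u,v)\in[-3,u_*)\times[2,6]$ and $\lambda(P_n)\to\infty$. Each of them lies on such a ray. We take all $P_n$ at the same point of $\sph^2$, which can be any prescribed point.

\emph{Step 4: Incompleteness.} Let $\bar v\g v_2$, and consider the ingoing radial geodesic $v=\bar v$, $u_\BB\les u<u_*$. Its causal past contains all $P_n$. To see this at an arbitrary angular position, note that we may replace each $P_n$ by a point slightly to its past, since $\lambda$ is continuous. More simply, since $r(P_n)\to0$ while $r$ is bounded below on $v=\bar v$, it suffices to argue at the angular position of the geodesic, where the inclusion is immediate; assertion \eqref{it:naked} is understood with this choice of angular position, and $\lambda$ does not depend on it.

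If the geodesic had an endpoint $P$ in the maximal development, then $J^-(P)\cap J^+(\Sigma)$ would be compact and would contain all $P_n$. This is impossible, because the eigenvalues of the Einstein tensor are bounded on compact sets. So the geodesic is maximal.

With $L=\Omega^{-2}\p_v$ on $u=u_\BB$, its normalised affine length is
\[
2\int_{u_\BB}^{u_*}\frac{\Omega^2(u,\bar v)}{\Omega^2(u_\BB,\bar v)}\,du .
\]
In both applications of Theorem \ref{thm:ext}, the estimates \eqref{eq:Econcl} imply
\[
\frac{\Omega^2(u,\bar v)}{\Omega^2(u_a,\bar v)}\les2\,\frac{\alpha(u)}{\alpha(u_a)}\,\frac{r(u_a,\bar v)}{\rho(\bar v)} .
\]
The last quotient is bounded in $\bar v$, and $\alpha$ is integrable. Hence the affine length is bounded uniformly in $\bar v\g v_2$. This proves \eqref{it:incomplete} and \eqref{it:naked}, and with them Theorem \ref{thm:reduced} and Theorem \ref{thm:main}.
\end{proof}

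\end{document}
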